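\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\lam}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hdim}{dim_{\mathsf{H}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[$L^q$ dimensions without inverse theorems]{On the $L^q$ dimensions of dynamically driven self-similar measures: a proof without inverse theorems}
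\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$L^q$ dimensions, self-similar measures, convolutions, exponential separation}
\subjclass[2020]{Primary: 28A80, Secondary: 37C45}

\begin{abstract}
We give a short, self-contained proof of P.~Shmerkin's formula for the $L^q$ dimensions of dynamically driven self-similar measures on the line, for all $1<q<\infty$ and with uniform convergence. This formula is the source of his solution to Furstenberg's intersection conjecture, and of his results on the densities of Bernoulli convolutions.

Earlier proofs depend on an inverse theorem for the $L^q$ norms of convolutions. We use instead the case of equality in H\"older's inequality, applied scale by scale, and a counting argument. No additive combinatorics, entropy, central limit theorem or multifractal analysis is involved.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

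\subsection{Intersections of Cantor sets and \texorpdfstring{$L^q$}{Lq} dimensions}

A conjecture of H.~Furstenberg \cite{Furstenberg70} predicted that closed subsets $A,B$ of the circle, invariant under multiplication by $2$ and by $3$ respectively, satisfy
\[
\hdim(A\cap B)\le \max(\hdim(A)+\hdim(B)-1,0).
\]
It was proved independently by P.~Shmerkin \cite{Shmerkin19} and M.~Wu \cite{Wu19}. Shmerkin derived it from a general formula for $L^q$ dimensions. With the same formula he showed that Bernoulli convolutions with parameter in $(1/2,1)$ have densities in all $L^q$ spaces, $q<\infty$, apart from a set of parameters of dimension zero. The purpose of this article is to prove that formula by elementary means.

Let $\DD_m$ be the partition of $\R$ into the intervals $[j2^{-m},(j+1)2^{-m})$, $j\in\Z$. For $q>1$, the \emph{$L^q$ dimension} of a compactly supported probability measure $\mu$ is
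\[
\liminf_{m\to\infty}-\frac{\log\sum_{I\in\DD_m}\mu(I)^q}{(q-1)m}.
\]
All logarithms have base $2$.

\subsection{Dynamically driven self-similar measures}

We recall the framework of \cite{Shmerkin19}. Write $\mathcal{A}$ for the set of probability measures on $\R$ with finite support. A sequence converges in $\mathcal{A}$ if its terms eventually have as many atoms as the limit, and the positions and masses of the atoms converge. For a finitely supported measure $\nu$, put $\|\nu\|_q^q=\sum_y\nu(y)^q$. Let $S_a(t)=at$.

A \emph{model} $(X,\bT,\Delta,\lam)$ consists of a map $\bT:X\to X$, a number $\lam\in(0,1)$, and a map $\Delta:X\to\mathcal{A}$ whose values are supported in a common bounded interval. It generates the measures
\[
\mu_{x,n}=*_{i=0}^{n-1}S_{\lam^i}\Delta(\bT^ix),\qquad \mu_x=*_{i=0}^{\infty}S_{\lam^i}\Delta(\bT^ix).
\]
The $\mu_x$ are called \emph{dynamically driven self-similar measures}, on account of the identity
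\begin{equation}\label{eq:self-sim}
\mu_x=\mu_{x,n}*S_{\lam^n}\mu_{\bT^nx}.
\end{equation}
When $X$ is a point, one obtains the homogeneous self-similar measures.

\begin{defn}
A model has \emph{exponential separation} with respect to a measure $\PP$ on $X$ if $\PP$-almost every $x$ admits a number $R>0$ and infinitely many $n$ with the following property: the sums $\sum_{i=0}^{n-1}\lam^it_i$, with $t_i\in\supp\Delta(\bT^ix)$, differ by at least $\lam^{Rn}$ for different choices of $(t_0,\dots,t_{n-1})$.
\end{defn}

\begin{thm}[{Shmerkin \cite[Theorem 1.11]{Shmerkin19}}]\label{thm:main}
Let $(X,\bT,\Delta,\lam)$ be a model in which $X$ is a compact metric space, and $\bT$ is a continuous map with a unique invariant Borel probability measure $\PP$. Suppose that $\Delta$ is continuous at $\PP$-almost every point, that $|\supp\Delta(x)|$ is bounded, and that the model has exponential separation with respect to $\PP$. Then, for every $q\in(1,\infty)$,
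\[
\lim_{m\to\infty}-\frac{\log\sum_{I\in\DD_m}\mu_x(I)^q}{(q-1)m}
=\min\left(\frac{\int_X\log\|\Delta\|_q^q\,d\PP}{(q-1)\log\lam},\,1\right),
\]
and the convergence is uniform over all $x\in X$.
\end{thm}

We make two comments on the hypotheses.
\begin{enumerate}[label={\upshape\alph*)}]
\item In \cite{Shmerkin19} it is also assumed that the $\mu_x$ have no atoms and that $x\mapsto\mu_x$ is almost everywhere continuous. We will have no use for these assumptions.
\item The continuity of $\bT$ is implicit in \cite{Shmerkin19}, where it enters through Lemma 4.7, and is explicit in \cite{CorsoShmerkin24}. It cannot be omitted.\footnote{Let $X=\{0,1\}\cup\{1+\frac1n:n\ge1\}$, $\bT(0)=\bT(1)=0$ and $\bT(1+\frac1n)=1+\frac1{n+1}$, so that $\PP=\delta_0$. Take $\lam=1/4$, and let $\Delta(x)$ be uniform on $\{0,1\}$ for $x=0$ and on $\{0,1,2\}$ otherwise. Then $\mu_0$ and $\mu_2$ have different $L^q$ dimensions.}
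\end{enumerate}

\subsection{Earlier proofs and related work}

The proof in \cite{Shmerkin19} adapts M.~Hochman's work \cite{Hochman14} on the Hausdorff dimension of self-similar measures. Its main step is a flattening theorem: if the $L^q$ dimension is less than $1$, then convolving with a measure that is not too concentrated improves the exponential bound on the $L^q$ norm of $\mu_x$. This is obtained by combining a multifractal analysis of $\mu_x$ with an inverse theorem for $L^q$ norms of convolutions. The inverse theorem rests on the asymmetric Balog--Szemer\'edi--Gowers Theorem and on J.~Bourgain's description of sets with small doubling \cite{Bourgain10}.

E.~Corso and Shmerkin \cite{CorsoShmerkin24} extended Theorem \ref{thm:main} to higher dimensions, with a proof that is simpler also on the line. It is the simplest earlier proof that we know of. It still requires an inverse theorem, taken from \cite{Shmerkin25}, which is in turn based on Hochman's theorem on the entropy of convolution powers. These methods are developed further by Shmerkin and S.~Usuki in \cite{ShmerkinUsuki26}.

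Short proofs exist for some consequences of Theorem \ref{thm:main}. T.~Austin \cite{Austin22} gave one for Furstenberg's conjecture. Very recently, the exact overlaps conjecture on the line was proved by OpenAI \cite{OpenAI26} and by S.~Kittle and C.~Kogler \cite{KittleKogler26}, and the latter authors report a short proof of Hochman's theorem in their supplementary material. The dimension formula of these two papers concerns Hausdorff dimension, which corresponds to the limit $q\downarrow1$. For $q>1$ one has to control sets of exponentially small measure, since these may carry almost all of the $L^q$ norm.

The only non-elementary results that we quote are Kingman's subadditive ergodic theorem and the uniform ergodic theorem for uniquely ergodic maps. We do not reprove the inverse theorem, which applies to arbitrary measures and has other uses. Our point is that Theorem \ref{thm:main} does not need it.

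\subsection{Outline of proof}

We obtain flattening from a convolution inequality, Theorem \ref{thm:convolution}. Let $f$ be the discretization of $\mu_x$ at scale $2^{-m}$, and let $\nu$ be another measure on $2^{-m}\Z$. By duality,
\[
\|\nu*f\|_q=\|f\|_q\sum_{y,z}\nu(y)\,F_y(z)^{1/q}\,G(z)^{1-1/q},
\]
where $F_y$ and $G$ are the probability measures proportional to $f(\cdot-y)^q$ and $(\nu*f)^q$. For each pair $(y,z)$ we zoom in towards $z$, and at every scale we compare the shapes of $F_y$ and $G$ at a fixed resolution. There are three observations.
\begin{enumerate}
\item Whenever the two shapes differ, H\"older's inequality is strict by a definite factor. Hence the pairs for which this happens at a positive proportion of scales can be discarded.
\item Whenever $G$ is as spread out near $z$ as Lebesgue measure, we also gain a factor, because the dimension is less than $1$. Again we can discard the pairs for which this happens often. Self-similarity is used only here.
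\item If $F_y$ and $F_{y'}$ both have the shape of $G$ at resolution $|y-y'|$, then this shape is nearly unchanged by a translation. This forces $G$ to be spread out, as in (2).
\end{enumerate}
It follows that each $z$ belongs to very few of the remaining pairs, and one more application of H\"older's inequality bounds their contribution by roughly $\|\nu\|_q\|f\|_q$.

This argument is the contribution of the article, and it draws on several known ideas. The principle that, in the absence of flattening, one factor must be uniform at the scales where the other one branches, is due to Bourgain \cite{Bourgain10} and Hochman \cite{Hochman14}. Observation (1) is a finite form of the multiplicative behavior of Hellinger integrals, which goes back to S.~Kakutani \cite{Kakutani48}; see also \cite[Chapter IV]{JacodShiryaev03}. To stay away from the endpoints of dyadic intervals we use the one-third trick of harmonic analysis; see e.g.\ \cite{Mei03}. The passage from flattening to Theorem \ref{thm:main} is a shortened form of the one in \cite{Shmerkin19}, which follows \cite{Hochman14} and uses a cocycle of F.~Nazarov, Y.~Peres and Shmerkin \cite{NPS12}.

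\subsection{Organization of the paper and notation}

The convolution inequality is stated in Section \ref{sec:inequality} and proved in Section \ref{sec:inequality-proof}. In Section \ref{sec:properties} we check that it applies to the measures $\mu_x$, and in Section \ref{sec:main-proof} we deduce Theorem \ref{thm:main}.

From now on $q\in(1,\infty)$ is fixed, and $q'=q/(q-1)$. We write $A=O(B)$ or $B=\Omega(A)$ if $|A|\le CB$ for a constant $C$, and $A=\Theta(B)$ if $A=O(B)$ and $B=O(A)$. Constants may always depend on $q$. Intervals denoted by $I$ or $J$ are closed on the left and open on the right. We also use the following symbols.

\medskip
\begin{center}
\begin{tabular}{ll}
\hline
$\delta_t$ & Unit mass at $t$\\
$|I|$ & Length of $I$\\
$3I$ & Interval of length $3|I|$ with the same center as $I$\\
$\CC_d(I)$ & Partition of $I$ into $2^d$ intervals of equal length\\
$\mu^{(m)}$ & Image of $\mu$ under $t\mapsto 2^{-m}\lfloor 2^mt\rfloor$\\
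$M_r(\mu)$ & $\sum_{j\in\Z}\mu([jr,(j+1)r))^q$, so that $M_{2^{-m}}(\mu)=\|\mu^{(m)}\|_q^q$\\
\hline
\end{tabular}
\end{center}

\section{An inequality for the \texorpdfstring{$L^q$}{Lq} norms of convolutions}\label{sec:inequality}

We isolate the one feature of self-similar measures that the argument needs: their $L^q$ norms decay inside every interval at least as fast as they do globally.

\begin{defn}
A family $\MM$ of probability measures on $[0,1)$ has \emph{local decay $\beta$} if for each $\gamma>0$ there is $d_0$ such that
\begin{equation}\label{eq:local-decay}
\Big(\sum_{J\in\CC_d(I)}\mu(3J)^q\Big)^{1/q}\le 2^{-(\beta-\gamma)d}\,\mu(3I)
\end{equation}
for all $d\ge d_0$, all $\mu\in\MM$ and all intervals $I\subset\R$ with $|I|\le1$.
\end{defn}

The choice $I=[0,1)$ shows that, uniformly over such a family,
\begin{equation}\label{eq:global-decay}
\|\mu^{(m)}\|_q\le 2^{-\beta m+o(m)}.
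\end{equation}
Young's inequality then gives $\|\nu*\mu^{(m)}\|_q\le2^{-\beta m+o(m)}\|\nu\|_1$. For Lebesgue measure, which has local decay $1/q'$, this cannot be improved. For smaller $\beta$ it can.

\begin{thm}\label{thm:convolution}
Let $\MM$ have local decay $\beta<1/q'$. For every $\sigma>0$ there are $\e>0$ and $m_0$ such that
\[
\|\nu*\mu^{(m)}\|_q\le 2^{-\beta m}\left(2^{\sigma m}\|\nu\|_q+2^{-\e m}\|\nu\|_1\right)
\]
for all $m\ge m_0$, all $\mu\in\MM$ and all finite measures $\nu$ on $2^{-m}\Z\cap[0,1)$.
\end{thm}

Thus there is an exponential gain over $2^{-\beta m}\|\nu\|_1$ as soon as $\|\nu\|_q/\|\nu\|_1$ is exponentially small. Together with Lemma \ref{lem:local-decay} below, this recovers the flattening theorem \cite[Theorem 5.1]{Shmerkin19}.

\section{Proof of the convolution inequality}\label{sec:inequality-proof}

\subsection{Matching two translates}

Let $d\ge6$ be an integer, let $F,G$ be probability measures on $\R$, and let $I$ be an interval. We call $J\in\CC_d(I)$ \emph{light} if
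\[
G(J)\le20\cdot2^{-d}\,G(I).
\]
We say that $F$ \emph{matches $G$ on $I$} if $F(I)>0$, $G(I)>0$ and
\[
\sum_{J\in\CC_d(I)}\left|\frac{F(J)}{F(I)}-\frac{G(J)}{G(I)}\right|<2^{-d}.
\]

\begin{lemma}\label{lem:translates}
Let $h=2^{-d}|I|$ and $h\le|t|<2h$. Suppose that $F$ and $F'=\delta_t*F$ both match $G$ on $I$. If $z\in I$ is at distance at least $|I|/6$ from the endpoints of $I$, then the interval of $\CC_d(I)$ containing $z$ is light.
\end{lemma}

\begin{proof}
Exchanging $F$ and $F'$ only changes the sign of $t$, so we may assume that $F'(I)\le F(I)$. Put $b=2^d$. Enumerate $\CC_d(I)$ as $J_1,\dots,J_b$, from left to right if $t>0$ and from right to left if $t<0$. Let $p_j=G(J_j)/G(I)$, and let $J_i$ be the interval containing $z$.

For $i\le j\le b-2$, consider
\[
K=J_i\cup\dots\cup J_j,\qquad K'=J_{i+1}\cup\dots\cup J_{j+2}.
\]
Since $K+t\subset K'$, we have $F(K)\le F'(K')$. As both measures match $G$,
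\[
p_i+\dots+p_j-\frac1b\le\frac{F(K)}{F(I)}\le\frac{F'(K')}{F'(I)}\le p_{i+1}+\dots+p_{j+2}+\frac1b.
\]
Cancelling common terms leaves
\[
p_i\le p_{j+1}+p_{j+2}+2/b.
\]
The assumption on $z$ gives $b-i+1\ge b/6$, so there are $b-i-1\ge b/6-2\ge b/9$ admissible values of $j$. Averaging over them, and using $\sum_jp_j=1$, we get $p_i\le18/b+2/b$.
\end{proof}

\subsection{Counting lemmas}

By a \emph{grid} we mean a translate $\GG_k=\{I+t:I\in\DD_k\}$, $k\ge0$, of the dyadic partitions, with $t$ independent of $k$. The intervals of $\GG_k$ are said to have \emph{level} $k$. The next lemma accumulates gains made at individual levels.

\begin{lemma}\label{lem:tree}
Let $m\ge d$, $a\in\R$ and $c,\delta>0$. Fix a grid, and let some of its intervals of levels $d,\dots,m$ be marked. Let $\theta$ be a measure on $[0,2)$, and let $u$ be a function such that $\theta(I)\le u(I)\le1$ for all intervals $I$ of levels $0,\dots,m$. Suppose that
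\begin{equation}\label{eq:one-step}
\sum_{\substack{J\in\CC_d(I)\\ \text{unmarked}}}u(J)+2^{cd}\sum_{\substack{J\in\CC_d(I)\\ \text{marked}}}u(J)\le2^{-ad}\,u(I)
\end{equation}
for all $I$ of levels $0,\dots,m-d$. Then
\[
\theta\{z: z\text{ lies in at least $\delta m$ marked intervals}\}=O_{a,d}\big(2^{-(a+c\delta)m}\big).
\]
\end{lemma}

\begin{proof}
We only consider intervals contained in one of the (at most three) intervals of level $0$ that meet $[0,2)$. Fix $0\le r<d$, and let $\ell=\lfloor(m-r)/d\rfloor$. For $0\le j\le\ell$ and $I\in\GG_{r+jd}$, let $n(I)$ count the marked intervals of levels $r+d,r+2d,\dots,r+jd$ that contain $I$, and set
\[
W_j=\sum_{I\in\GG_{r+jd}}2^{cd\,n(I)}u(I).
\]
Then $W_0\le3\cdot2^d$, and $W_{j+1}\le2^{-ad}W_j$ by \eqref{eq:one-step}. Let $N_r(z)$ count the marked intervals that contain $z$ and have level congruent to $r$ modulo $d$. Since $|\ell d-m|\le2d$,
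\[
\int2^{cd\,N_r}\,d\theta\le W_\ell=O_{a,d}(2^{-am}).
\]
A point in at least $\delta m$ marked intervals has $N_r(z)\ge\delta m/d$ for some $r$. The claim follows from Markov's inequality, summed over $r$.
\end{proof}

\begin{lemma}\label{lem:distances}
Let $A\subset\R$ and $\cS\subset\Z$ be finite sets. If all distances between distinct points of $A$ lie in $\bigcup_{k\in\cS}[2^{-k},2^{1-k})$, then $|A|\le2^{|\cS|}$.
\end{lemma}

\begin{proof}
This is clear if $\cS$ is empty. Otherwise let $k=\min\cS$. The diameter of $A$ is less than $2^{1-k}$, so $A$ is the union of two sets of diameter less than $2^{-k}$. Each of them satisfies the hypothesis with $\cS\setminus\{k\}$, and we conclude by induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:convolution}}

\begin{proof}[Proof of Theorem \ref{thm:convolution}]
We first choose the parameters, which depend only on $q,\beta,\sigma$ and $\MM$. Pick $\delta\in(0,1)$ so small that
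\begin{equation}\label{eq:delta}
\delta^{-5\delta}(1+2\delta)\le2^{\sigma/2}.
\end{equation}
Let $\kappa=1/q'-\beta>0$ and $\gamma=\kappa\delta/4$. Fix $d\ge6$ such that \eqref{eq:local-decay} holds and $2^{\gamma d}\ge61$. Two probability vectors $v,w$ with $2^d$ entries satisfy $\sum_iv_i^{1/q}w_i^{1/q'}\le1$, with equality only if $v=w$. By compactness, there is $\eta>0$ such that
\begin{equation}\label{eq:strict-Holder}
\sum_i|v_i-w_i|\ge2^{-d}\quad\Longrightarrow\quad\sum_iv_i^{1/q}w_i^{1/q'}\le2^{-\eta d}.
\end{equation}
Set $\e=\delta\min(\kappa,\eta)/3$. Implicit constants may depend on these parameters, and $m$ is taken large in terms of them and of $\MM$. In particular, $\delta m\ge d$.

Let $f=\mu^{(m)}$, and assume $\nu\ne0$. Throughout, $y$ ranges over $2^{-m}\Z\cap[0,1)$ and $z$ over $2^{-m}\Z\cap[0,2)$. Define measures on the latter set by
\[
F_y(z)=\frac{f(z-y)^q}{\|f\|_q^q},\qquad G(z)=\frac{(\nu*f)(z)^q}{\|\nu*f\|_q^q},\qquad\theta_y(z)=f(z-y)\,G(z)^{1/q'}.
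\]
The first two are probability measures, and
\begin{equation}\label{eq:duality}
\|\nu*f\|_q=\sum_{y,z}\nu(y)\,\theta_y(z).
\end{equation}

We work with two grids: the dyadic one and its translate by $1/3$. At each level $k\ge0$, the endpoints of the first are at distance at least $2^{-k}/3$ from those of the second. Hence every point is at distance at least $2^{-k}/6$ from the level $k$ endpoints in one of the grids.

In either grid, an interval $J$ of level $k\in\{d,\dots,m\}$ belongs to $\CC_d(I)$ for a unique $I$ of level $k-d$. Lightness of $J$ refers to this $I$, and we call $J$ \emph{$y$-mismatched} if $F_y$ does not match $G$ on $I$. Let $\cS(y,z)\subset\{1,\dots,m\}$ consist of all $k<d$, together with all $k\ge d$ such that $z$ lies in a light or $y$-mismatched interval of level $k$ in at least one of the grids. Finally, let
\[
E=\{(y,z):|\cS(y,z)|\le5\delta m\}.
\]

\medskip
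\noindent\textbf{Step 1: mismatched intervals are rare.}
Fix $y$ and one of the grids, and mark the $y$-mismatched intervals. Let
\[
u(I)=F_y(I)^{1/q}\,G(I)^{1/q'}.
\]
The measure $\theta=\theta_y/\|f\|_q$ gives mass $F_y(z)^{1/q}G(z)^{1/q'}$ to $z$. By H\"older's inequality, $\theta(I)\le u(I)\le1$ and $\sum_{J\in\CC_d(I)}u(J)\le u(I)$. If $F_y$ does not match $G$ on $I$, then the last bound improves to $2^{-\eta d}u(I)$: this is trivial if $u(I)=0$, and follows from \eqref{eq:strict-Holder} otherwise. So Lemma \ref{lem:tree} applies with $a=0$ and $c=\eta$. Recalling \eqref{eq:global-decay}, we obtain
\begin{equation}\label{eq:mismatched}
\theta_y\{z: z\text{ lies in at least $\delta m$ $y$-mismatched intervals}\}\le2^{-(\beta+\eta\delta)m+o(m)}.
\end{equation}

\medskip
\noindent\textbf{Step 2: light intervals are rare.}
Again fix $y$ and one of the grids. This time mark the light intervals, and let
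\[
u(I)=\mu(3I-y)\,G(I)^{1/q'}.
\]
If $|I|\ge2^{-m}$, then $f(I-y)\le\mu(3I-y)$, and so $\theta_y(I)\le u(I)\le1$. H\"older's inequality and \eqref{eq:local-decay}, applied to $I-y$, give
\[
\sum_{J\in\CC_d(I)}u(J)\le\Big(\sum_{J\in\CC_d(I)}\mu(3J-y)^q\Big)^{1/q}G(I)^{1/q'}\le2^{-(\beta-\gamma)d}\,u(I).
\]
The intervals $3J$ lie in $3I$ and cover each point at most three times. Therefore
\[
2^{\kappa d}\sum_{\substack{J\in\CC_d(I)\\ \text{light}}}u(J)\le2^{\kappa d}\cdot3\mu(3I-y)\cdot20\cdot2^{-d/q'}G(I)^{1/q'}=60\cdot2^{-\beta d}\,u(I).
\]
Since $2^{\gamma d}\ge61$, adding these bounds gives \eqref{eq:one-step} with $a=\beta-2\gamma=\beta-\kappa\delta/2$ and $c=\kappa$. By Lemma \ref{lem:tree},
\begin{equation}\label{eq:light}
\theta_y\{z: z\text{ lies in at least $\delta m$ light intervals}\}=O\big(2^{-(\beta+\kappa\delta/2)m}\big).
\end{equation}

\medskip
\noindent\textbf{Step 3: each $z$ belongs to few pairs of $E$.}
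Fix $z$. Given $y\ne y'$, there is $k\in\{1,\dots,m\}$ with $2^{-k}\le|y-y'|<2^{1-k}$. We claim that
\begin{equation}\label{eq:claim}
k\in\cS(y,z)\cup\cS(y',z).
\end{equation}
We may assume $k\ge d$. In one of the grids, $z$ lies in an interval $I$ of level $k-d$ and is at distance at least $|I|/6$ from its endpoints. Let $J\in\CC_d(I)$ contain $z$. If $J$ is neither $y$-mismatched nor $y'$-mismatched, then $F_y$ and $F_{y'}=\delta_{y'-y}*F_y$ both match $G$ on $I$, so $J$ is light by Lemma \ref{lem:translates}. In all cases \eqref{eq:claim} holds.

By \eqref{eq:claim} and Lemma \ref{lem:distances}, a given set $\cS\subset\{1,\dots,m\}$ equals $\cS(y,z)$ for at most $2^{|\cS|}$ values of $y$. Using \eqref{eq:delta}, we deduce that
\begin{equation}\label{eq:few}
|\{y:(y,z)\in E\}|\le\sum_{|\cS|\le5\delta m}2^{|\cS|}\le\delta^{-5\delta m}\sum_{\cS}(2\delta)^{|\cS|}\le2^{\sigma m/2}.
\end{equation}

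\medskip
\noindent\textbf{Step 4: conclusion.}
If $(y,z)\notin E$, then $\cS(y,z)$ has more than $4\delta m$ elements $k\ge d$. Hence, for one of the two grids, $z$ lies in one of the two sets estimated in \eqref{eq:mismatched} and \eqref{eq:light}. These estimates are uniform in $y$, $\mu$ and $\nu$, so for large $m$
\[
\sum_{(y,z)\notin E}\nu(y)\,\theta_y(z)\le2^{-(\beta+\e)m}\|\nu\|_1.
\]
For the remaining pairs, H\"older's inequality, \eqref{eq:few} and \eqref{eq:global-decay} yield
\begin{align*}
\sum_{(y,z)\in E}\nu(y)\,\theta_y(z)&\le\Big(\sum_{y,z}\nu(y)^qf(z-y)^q\Big)^{1/q}\Big(\sum_{(y,z)\in E}G(z)\Big)^{1/q'}\\
&\le\|\nu\|_q\,\|f\|_q\,2^{\sigma m/2}\le2^{(\sigma-\beta)m}\|\nu\|_q.
\end{align*}
In view of \eqref{eq:duality}, the theorem is proved.
\end{proof}

\section{Properties of dynamically driven self-similar measures}\label{sec:properties}

The facts in this section are known; compare \cite[Section 4]{Shmerkin19}. We prove them in the form that we need. Fix a model as in Theorem \ref{thm:main}. Implicit constants may depend on the model, but not on the point $x\in X$.

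\subsection{Preliminary lemmas}

\begin{lemma}\label{lem:comparison}
Let $\mu,\mu'$ be the laws of bounded random variables $V,V'$ on the same probability space. Suppose that $C^{-1}\le r'/r\le C$, and that $|V-V'-t|\le Cr$ for some constant $t\in\R$. Then $M_r(\mu)=\Theta_C(M_{r'}(\mu'))$.
\end{lemma}

\begin{proof}
Partition the probability space according to the value of $\lfloor V/r\rfloor$, and also according to the value of $\lfloor V'/r'\rfloor$. Each cell of either partition meets $O_C(1)$ cells of the other. Now apply the inequality $(\sum_{i=1}^Na_i)^q\le N^{q-1}\sum_{i=1}^Na_i^q$.
\end{proof}

Applying a fixed increasing affine map to all the $\Delta(x)$ preserves the hypotheses of Theorem \ref{thm:main}. It transforms all the $\mu_x$ by a fixed affine map, so by the lemma it does not affect the conclusion either. We may thus assume that $\supp\Delta(x)\subset[0,(1-\lam)/2]$, so that all $\mu_x$ and $\mu_{x,n}$ are supported in $[0,1)$. H\"older's inequality then gives
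\begin{equation}\label{eq:trivial}
\Omega(r^{q-1})\le M_r(\mu_x)\le1\qquad(0<r\le1),
\end{equation}
while \eqref{eq:self-sim} and Lemma \ref{lem:comparison} give
\begin{equation}\label{eq:truncation}
M_{\lam^n}(\mu_{x,n})=\Theta\big(M_{\lam^n}(\mu_x)\big).
\end{equation}

\begin{lemma}\label{lem:decomposition}
Given $x\in X$ and $n,m\in\N$, there are finitely many measures $\nu_j$ on $2^{-m}\Z\cap[0,1)$ such that
\[
M_{\lam^n2^{-m}}(\mu_x)\le O(1)\sum_j\big\|\nu_j*\mu_{\bT^nx}^{(m)}\big\|_q^q
\]
and
\[
\sum_j\|\nu_j\|_1^q=M_{\lam^n}(\mu_{x,n}),\qquad\sum_j\|\nu_j\|_q^q=M_{\lam^n2^{-m}}(\mu_{x,n}).
\]
\end{lemma}

\begin{proof}
Let $\rho=S_{\lam^{-n}}\mu_{x,n}$, and cut $\rho^{(m)}$ at the integers to write $\rho^{(m)}=\sum_{j\in\Z}\delta_j*\nu_j$, with each $\nu_j$ supported in $[0,1)$. The two identities hold by construction. By \eqref{eq:self-sim}, $S_{\lam^{-n}}\mu_x=\rho*\mu_{\bT^nx}$. Rounding two numbers down to $2^{-m}\Z$ changes their sum by less than $2^{1-m}$, so Lemma \ref{lem:comparison} shows that
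\[
M_{\lam^n2^{-m}}(\mu_x)=M_{2^{-m}}(\rho*\mu_{\bT^nx})\le O(1)\Big\|\sum_j\delta_j*\nu_j*\mu_{\bT^nx}^{(m)}\Big\|_q^q.
\]
The $j$-th summand is supported in $[j,j+2)$. Hence at most two summands are non-zero at any point, and the inequality follows.
\end{proof}

\subsection{The exponent of the model}

We use two classical theorems. Note that $\PP$ is ergodic, being the only invariant probability measure.
\begin{enumerate}[label={\upshape(E\arabic*)}]
\item (Kingman \cite{Kingman68}.) If $\phi_n\in L^1(\PP)$ satisfy $\phi_{n+n'}\le\phi_n+\phi_{n'}\circ\bT^n$, then $\phi_n/n\to\inf_k\frac1k\int\phi_k\,d\PP$ almost everywhere.
\item If $\phi:X\to\R$ is bounded and continuous at $\PP$-almost every point, then $\frac1n\sum_{i=0}^{n-1}\phi\circ\bT^i\to\int\phi\,d\PP$ uniformly on $X$.
\end{enumerate}
For continuous $\phi$, (E2) is part of \cite[Theorem 4.10]{EinsiedlerWard11}. In general, the upper and lower semicontinuous envelopes of $\phi$ agree almost everywhere, so $\phi$ lies between two continuous functions with arbitrarily close integrals.

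The cocycle in the next proof comes from \cite{NPS12}, and the uniform bound is an instance of a theorem of A.~Furman \cite{Furman97}.

\begin{prop}\label{prop:exponent}
There is $\tau\in[0,q-1]$ such that, as $r\downarrow0$:
\begin{enumerate}[label={\upshape(\roman*)}]
\item $M_r(\mu_x)=r^{\tau+o(1)}$ for $\PP$-almost every $x$;
\item $\sup_{x\in X}M_r(\mu_x)\le r^{\tau-o(1)}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:comparison}, it is enough to consider $r=\lam^n$. Apply Lemma \ref{lem:decomposition} with $2^{-m}=\Theta(\lam^{n'})$. Young's inequality $\|\nu*f\|_q\le\|\nu\|_1\|f\|_q$, together with \eqref{eq:truncation} and Lemma \ref{lem:comparison}, gives
\[
M_{\lam^{n+n'}}(\mu_x)\le O(1)\,M_{\lam^n}(\mu_x)\,M_{\lam^{n'}}(\mu_{\bT^nx}).
\]
To gain continuity in $x$, we average over translations and set
\[
\phi_n(x)=C+\log\int_0^1M_{\lam^n}(\delta_t*\mu_{x,n})\,dt.
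\]
By Lemma \ref{lem:comparison}, $\phi_n(x)=C+\log M_{\lam^n}(\mu_x)+O(1)$. So each $\phi_n$ is bounded and, if the constant $C$ is large enough, $\phi_{n+n'}\le\phi_n+\phi_{n'}\circ\bT^n$ on all of $X$. For almost every $x$, the map $\Delta$ is continuous at all the points $\bT^ix$. At such an $x$, the integrand is continuous in $x$ for all but finitely many $t\in[0,1]$, and hence $\phi_n$ is continuous at $x$ by dominated convergence.

Define $\tau$ by $\tau\log\lam=\inf_k\frac1k\int\phi_k\,d\PP$. Then (i) follows from (E1), and $\tau\in[0,q-1]$ by \eqref{eq:trivial}.

For (ii), fix $k$. Given $0\le i<k$, split $\{0,\dots,n-1\}$ into an initial block of length $i$, consecutive blocks of length $k$, and a final block of length less than $k$. Applying subadditivity to these blocks and averaging over $i$, we get
\[
\phi_n(x)\le\frac1k\sum_{j=0}^{n-k}\phi_k(\bT^jx)+O_k(1).
\]
By (E2), $\limsup_n\sup_x\phi_n(x)/n\le\frac1k\int\phi_k\,d\PP$. Taking the infimum over $k$ proves (ii).
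\end{proof}

\subsection{Local decay}

The following is a version of \cite[Proposition 4.13(ii)]{Shmerkin19}. The argument goes back to Peres and B.~Solomyak \cite{PeresSolomyak00}.

\begin{lemma}\label{lem:local-decay}
The family $\{\mu_x:x\in X\}$ has local decay $\tau/q$.
\end{lemma}

\begin{proof}
Let $|I|\le1$ and $d\ge1$, and let $n$ be the least integer with $\lam^n\le|I|/2$. By \eqref{eq:self-sim},
\[
\mu_x=\sum_t\mu_{x,n}(t)\,\omega_t,\qquad\text{where }\omega_t=\delta_t*S_{\lam^n}\mu_{\bT^nx}.
\]
The support of $\omega_t$ has diameter less than $|I|/2$. So if it meets $3J$ for some $J\in\CC_d(I)$, then it is contained in $3I$. The weights $\mu_{x,n}(t)$ of these $t$ therefore add up to at most $\mu_x(3I)$.

Each $3J$ consists of three consecutive cells of a partition of $\R$ into intervals of length $2^{-d}|I|=\Theta(2^{-d}\lam^n)$. By Lemma \ref{lem:comparison} and Proposition \ref{prop:exponent}(ii),
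\[
\sum_{J\in\CC_d(I)}\omega_t(3J)^q\le O(1)\,M_{2^{-d}}(\mu_{\bT^nx})\le2^{-\tau d+o(d)},
\]
uniformly in $x$, $t$ and $I$. The triangle inequality in $\ell^q(\CC_d(I))$ now gives
\[
\Big(\sum_{J\in\CC_d(I)}\mu_x(3J)^q\Big)^{1/q}\le2^{-\tau d/q+o(d)}\,\mu_x(3I).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main-proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write
\[
\wt\tau=\frac{\int_X\log\|\Delta\|_q^q\,d\PP}{\log\lam},\qquad\Pi_n(x)=\prod_{i=0}^{n-1}\|\Delta(\bT^ix)\|_q^q.
\]
We must show that $M_r(\mu_x)=r^{\min(\wt\tau,q-1)+o(1)}$ as $r\downarrow0$, uniformly in $x$.

The function $\log\|\Delta\|_q^q$ is almost everywhere continuous, and it is bounded because the number of atoms is. By (E2),
\begin{equation}\label{eq:product}
\Pi_n(x)=\lam^{\wt\tau n+o(n)}\quad\text{uniformly in }x.
\end{equation}
Merging atoms cannot decrease the sum of the $q$-th powers of their masses, so $M_{\lam^n}(\mu_{x,n})\ge\Pi_n(x)$. Combining this with \eqref{eq:trivial}, \eqref{eq:truncation} and Lemma \ref{lem:comparison}, we get
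\[
\inf_{x\in X}M_r(\mu_x)\ge r^{\min(\wt\tau,q-1)+o(1)}.
\]
By Proposition \ref{prop:exponent}(ii), the matching uniform upper bound will follow once we know that $\tau\ge\min(\wt\tau,q-1)$. We therefore assume that $\tau<q-1$, and prove that $\tau\ge\wt\tau$.

Fix a point $x$ for which Proposition \ref{prop:exponent}(i) holds, and for which the separation property holds with some $R$ and all $n$ in an infinite set $\mathcal{N}$. Choose $L\in\N$ with $2^{-L}\le\lam^R$. Let $n\in\mathcal{N}$ and $m=Ln$. An interval of length $\lam^n2^{-m}<\lam^{Rn}$ contains the sum $\sum_{i<n}\lam^it_i$ for at most one choice of $(t_i)$, so
\[
M_{\lam^n2^{-m}}(\mu_{x,n})=\Pi_n(x).
\]

By Lemma \ref{lem:local-decay}, Theorem \ref{thm:convolution} applies to the measures generated by the model, with $\beta=\tau/q<1/q'$. Fix $\sigma>0$, and let $\e>0$ be given by that theorem. Apply it to each of the convolutions in Lemma \ref{lem:decomposition}, take $q$-th powers and sum over $j$. Using \eqref{eq:truncation}, we obtain for all large $n\in\mathcal{N}$
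\[
M_{\lam^n2^{-m}}(\mu_x)\le O(1)\,2^{-\tau m}\left(2^{q\sigma m}\,\Pi_n(x)+2^{-q\e m}M_{\lam^n}(\mu_x)\right).
\]
Now multiply by $2^{\tau m}$, take $n$-th roots, and let $n\to\infty$ in $\mathcal{N}$. By Proposition \ref{prop:exponent}(i) and \eqref{eq:product},
\[
\lam^\tau\le\max\left(2^{q\sigma L}\lam^{\wt\tau},\,2^{-q\e L}\lam^\tau\right).
\]
The second entry is strictly smaller than $\lam^\tau$, and hence $\lam^\tau\le2^{q\sigma L}\lam^{\wt\tau}$. As $L$ does not depend on $\sigma$, we may let $\sigma\downarrow0$ to conclude that $\tau\ge\wt\tau$.
\end{proof}

\end{document}
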